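\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{sledst}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{utver}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{exa}[theor]{Example}
\newtheorem{observ}[theor]{Observation}
\newtheorem{rem}[theor]{Remark}
\newtheorem*{conven}{Convention}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\dv}{div}
\def\sym{\mathfrak S}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\O{\mathcal O}

\begin{document}

\title[Galois groups of rationally connected problems]{Galois groups of polynomial systems and other enumerative problems with rationally connected solution spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

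\begin{abstract}
Consider a system $f_1(x)=y_1,\ldots,f_n(x)=y_n$ with arbitrary rational functions $f_i$ of $n$ variables, or any enumerative problem whose solution space is a rationally connected $n$-fold. If its Galois group is primitive, we show that the simple factor of the socle is cyclic, alternating, or a classical group over a field of bounded size, with finitely many exceptions for each $n$. Thus only finitely many of the groups $PSL_2(q)$, and only finitely many exceptional groups of Lie type, are Galois groups of systems in $n$ variables. This extends to all dimensions the results of Liebeck, Saxl and Shalev on the Guralnick--Thompson conjecture.

The main step is a substitute for the Riemann--Hurwitz formula. If a finite group $G$ acts on an $n$-fold $Y$ of general type, and every non-trivial element fixes at most a fraction $\varepsilon(n)$ of $G/H$, then $Y/H$ is of general type. For $n\geqslant4$, the passage to Galois closures not of general type relies on two recent preprints.
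\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Equations in one variable.}
Let $f\in\C(x)$ have degree $d$. Analytic continuation in $y$ permutes the roots of the equation $f(x)=y$, and the resulting permutations form its Galois group $G\subset\sym_d$. For generic $f$ this is all of $\sym_d$. Powers, Chebyshev polynomials and Latt\`es maps give solvable groups.

Guralnick and Thompson \cite{GT} conjectured that, apart from cyclic and alternating groups, only finitely many simple groups occur as composition factors of such $G$. Liebeck and Saxl \cite{LSa} excluded the groups of Lie type over large fields. Liebeck and Shalev \cite{LSh} reduced the question to classical groups acting on subspaces, and Frohardt and Magaard \cite{FM} finished the proof. See \cite{NZ} for a more precise classification. Geometry enters the first two steps through the following consequence of the Riemann--Hurwitz formula.

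\begin{observ}\label{obs}
If a finite group $G$ acts faithfully on a curve $Y$ of genus at least $2$, and $Y/H$ has genus at most $1$, then some non-trivial element of $G$ fixes a definite proportion of the set $G/H$.
\end{observ}

In several variables, the Galois group has been studied for systems with generic coefficients. For reduced irreducible supports it is symmetric \cite{E}. For many non-reduced supports it is a wreath product, by the work of Esterov and Lang \cite{EL}. That paper also records an empirical rule: the Galois groups met in enumerative geometry tend to be imprimitive or to contain the alternating group. It develops tools for the imprimitive case. Here we ask which primitive groups can occur, with no genericity assumption at all.

\subsection{Structure of the paper.}
There are two results.

(1) Theorem \ref{thmain} restricts the primitive Galois groups of enumerative problems with rationally connected solution spaces. It is proved in Section \ref{secgroups}.

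(2) Its proof rests on Theorem \ref{thfpr}, the extension of Observation \ref{obs} to all dimensions. This is proved in Section \ref{secfpr}.

The literal statement of the Guralnick--Thompson conjecture is false already for two variables, see Example \ref{exalattes}.

\subsection{Enumerative problems.}
All varieties are complex and irreducible. An \emph{enumerative problem} of dimension $n$ and degree $d$ is a dominant rational map $X\dashrightarrow Z$ of degree $d$ between $n$-folds. We call $X$ its \emph{solution space}. Its \emph{Galois closure} is a smooth projective variety $Y$ whose function field is the Galois closure of $\C(X)/\C(Z)$. We choose $Y$ so that the \emph{Galois group} $G$ acts on it regularly. Then $Z$ and $X$ are birational to $Y/G$ and $Y/H$, and $G$ permutes the $d$ solutions as it permutes $G/H$.

\begin{exa}
1) Algebraically independent functions $f_1,\ldots,f_n\in\C(x_1,\ldots,x_n)$ define a problem with solution space $\C^n$.

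2) The solution spaces of sparse systems and of Schubert problems are rational as well.

3) Every finite transitive group occurs for some rationally connected solution space: take $V/H\to V/G$ for a faithful representation $V$. So any restriction has to depend on $n$.
\end{exa}

The group $G$ is \emph{primitive} if the problem is not a composition of two problems of smaller degree. Every problem is a composition of primitive ones, and their solution spaces are rationally connected if $X$ is. The \emph{socle} of a primitive group is the product of its minimal normal subgroups. It has the form $S^t$ for a simple group $S$.

\begin{theor}\label{thmain}
For every $n$ there is a constant $C$ with the following property. Consider an enumerative problem of dimension $n$ with rationally connected solution space, whose Galois group $G$ is primitive with socle $S^t$. Then at least one of the following holds.

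1) $|S|\leqslant C$.

2) $S$ is an alternating group.

3) $S$ is a classical group over a field with at most $C$ elements, and $G$ is contained in $L\wr\sym_t$ in product action, where $L$ has socle $S$ and is taken in a subspace action.

4) The Galois closure is not of general type, and $S$ is cyclic.
\end{theor}

Subspace actions are understood as in \cite{LSh} and \cite{BG}. Case 4) is the analogue of powers, Chebyshev polynomials and Latt\`es maps, whose Galois closures have genus at most $1$.

\begin{rem}\label{remdep}
The words ``and $S$ is cyclic'' in case 4) use two facts in dimensions $k\leqslant n$.

(A) Every smooth projective $k$-fold that is not uniruled has a good minimal model.

(B) Take a projective $k$-fold with canonical singularities and $K\sim_\Q0$, and the singular Ricci-flat K\"ahler metric of \cite{EGZ} in an ample class. Then the metric completion of the smooth locus is an $RCD(0,2k)$ space.

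Fact (A) is classical for $k\leqslant3$, and a proof in all dimensions has been announced in \cite{O}. Fact (B) is classical for $k\leqslant2$; it is due to \cite{FGS} for $k=3$ and to \cite{GSS} in general. The preprints \cite{O} and \cite{GSS} are very recent. A reader who prefers not to rely on them should regard those words, and Corollary \ref{cor}, as conditional for $n\geqslant4$. Theorem \ref{thfpr} and the rest of Theorem \ref{thmain} do not use (A) or (B).
\end{rem}

\begin{sledst}\label{cor}
Consider all enumerative problems of a given dimension $n$ with rationally connected solution spaces, primitive or not.

1) Their Galois groups include only finitely many simple groups of Lie type of each rank. In particular, they include only finitely many groups $PSL_2(q)$ and finitely many exceptional simple groups of Lie type.

2) If the Galois group is $3$-transitive, and the degree is large enough and not a power of $2$, then the Galois group is alternating or symmetric.
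\end{sledst}

\subsection{Quotients of varieties of general type.}
For a permutation $g$, let $\fpr(g)$ be the proportion of points that it fixes. For a variety $X$, let $\vol(X)$ be the volume of the canonical divisor of a smooth projective model. It is positive exactly when $X$ is of general type.

\begin{theor}\label{thfpr}
For every $n$ there are constants $\varepsilon,c>0$ with the following property. Let a finite group $G$ act faithfully on a smooth projective $n$-fold $Y$ of general type, and let $H\subset G$ be a subgroup. Assume that $\fpr(g)\leqslant\varepsilon$ on $G/H$ for all $g\neq1$. Then $Y/H$ is of general type, and
$$\vol(Y/H)\geqslant c\cdot\vol(Y)/|H|.$$
\end{theor}

\begin{rem}
1) The closest earlier result that we know is Borisov's theorem \cite{Bo}: all but finitely many subgroups of finite index in $Sp_4(\Z)$ give Siegel threefolds of general type. As there, we count invariant pluricanonical forms and subtract the conditions imposed by ramification and singularities. In \cite{Bo} all the quotients cover one fixed orbifold. Here $Y/G$ is arbitrary, and its volume is unbounded.

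2) The difficulty is to bound the number of conditions \emph{linearly} in the volume. They are imposed by divisors that may appear only after many blow-ups of $Y/G$. Proposition \ref{propextract} extracts all the relevant ones at once, by a linear system of pluricanonical forms of bounded weight. The procedure resembles N\'eron's smoothening, and its progress is measured by the Mather log discrepancy of \cite{dFEI}.
\end{rem}

\subsection{Unexpected composition factors.}
Theorem \ref{thmain} is about the socle, and it cannot be extended to all composition factors.

\begin{exa}\label{exalattes}
The curves $y^2=x^3+x+s$ form a non-isotrivial pencil of elliptic curves that fills the $(x,y)$-plane. Fiberwise multiplication by a prime $p$ is a rational self-map of the plane of degree $p^2$. For large $p$, the monodromy of the $p$-torsion is $SL_2(\F_p)$, so the Galois group is $\F_p^2\rtimes SL_2(\F_p)$. Hence $PSL_2(p)$ is a composition factor for a system in two variables, although for large $p$ it is never the whole Galois group.

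The Galois closure here is an elliptic surface, and $\fpr(g)\leqslant1/p$ for $g\ne1$. So the general type assumption in Theorem \ref{thfpr} cannot be dropped.
\end{exa}

\begin{rem}
We do not settle the following questions.

1) Can case 3) of Theorem \ref{thmain} be omitted? For $n=1$ it can, by \cite{FM}. These groups may contain elements that fix about $1/q$ of the solutions, so Theorem \ref{thfpr} does not apply to them.

2) Which composition factors can $G/S^t$ have, and how large can $t$ be?

3) What are explicit values of $C$ and $\varepsilon$?
\end{rem}

\section{Deficient divisors and the proof of Theorem \ref{thfpr}}\label{secfpr}

\begin{conven}
In this section $Y$, $G$ and $H$ are as in Theorem \ref{thfpr}, and we put $Z=Y/G$, $X=Y/H$, $d=[G:H]$ and $v=\vol(Y)/|G|$. The constants $c_1,c_2,\ldots$ are positive and depend only on $n$. ``Bounded'' means bounded in terms of $n$.
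\end{conven}

\subsection{Preliminaries on pluricanonical forms.}
A \emph{form of weight $m$} is a rational $m$-canonical form. A \emph{divisor over} $Z$ is a prime divisor $E$ on some normal projective birational model of $Z$, identified with its valuation. The \emph{log order} of a form $\omega$ of weight $m$ is
$$a_E(\omega)=\ord_E\omega+m.$$
It is additive under products. If a divisor $F$ over a finite cover lies above $E$ with ramification index $\rho$, then $a_F(\omega)=\rho\, a_E(\omega)$. The form is regular on a smooth projective model if and only if $a_E(\omega)\geqslant m$ for all $E$, and it is enough to check this for the divisors on that model.

Let $e(E)$ be the ramification index of $E$ in $\C(Y)$. The $G$-invariant regular forms of weight $m$ on $Y$ make up the space
$$R_m=\{\omega\mid a_E(\omega)\geqslant m/e(E)\text{ for all divisors $E$ over }Z\}.$$
By a \emph{model} we mean a smooth projective variety $W$ with a birational morphism to $Z$. Put $\Delta_W=\sum_{E\subset W}(1-1/e(E))E$, and let $\Sigma_W\leqslant2\Delta_W$ be its support, that is, the branch divisor. The image of every prime divisor of $Y$ is a divisor on $Z$, and so appears on $W$. Hence
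$$R_m=H^0\big(W,\lfloor m(K_W+\Delta_W)\rfloor\big),\qquad \vol(K_W+\Delta_W)=v.$$

For a non-zero subspace $U\subset R_k$, let $a_E(U)$ be the minimum of $a_E$ on $U$, and let $Z_U\subset\P(U^*)$ be the image of $Z$. We call $U$ \emph{birational} if $Z\dashrightarrow Z_U$ is. If a model $W$ maps to $Z_U$, the pullback of $\O(1)$ is denoted by $M_U$. It is the sheaf of forms generated by $U$, so $k(K_W+\Delta_W)-M_U$ is $\Q$-effective. If $UU'$ is the span of the products, then $Z_{UU'}$ is the image of $Z$ in $Z_U\times Z_{U'}$, and $M_{UU'}=M_U+M_{U'}$.

For birational $U$, let $\O_{U,E}$ be the local ring of $Z_U$ at the center of $E$, and put
$$\hat a_U(E)=\min\{a_E(df_1\wedge\ldots\wedge df_n)\mid f_i\in\O_{U,E}\}\geqslant1.$$
Choose $u_0,\ldots,u_n\in U$ without common zeros on $Z_U$. The \emph{Jacobian form}
$$J_U=u_0^{n+1}\,d(u_1/u_0)\wedge\ldots\wedge d(u_n/u_0)$$
is non-zero, has weight $(n+1)k+1$, and only changes sign when the $u_i$ are permuted. For every $E$, one of the $u_i$ has $a_E(u_i)=a_E(U)$. Therefore
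\begin{equation}\label{eqjac}
a_E(J_U)\geqslant(n+1)\,a_E(U)+\hat a_U(E).
\end{equation}
In particular, $K_W+(n+1)M_U$ has a non-zero section.

Besides the standard facts of \cite{KM}, \cite{La} and \cite{BCHM}, we need two theorems.

\begin{theor}[{\cite[Theorem 1.4]{HMX}}]\label{thhmx}
There is $r_0$, depending only on $n$, such that $R_{r_0}$ is birational.
\end{theor}

\begin{theor}[{\cite[Variant 1.6]{PS}}]\label{thps}
Let $(W,B)$ be a projective log canonical pair with $r(K_W+B)$ Cartier, and let $f$ be a morphism from $W$ to an $n$-dimensional subvariety of a projective space. Then the sheaf $f_*\O_W(r(K_W+B))\otimes\O(r(n+1))$ is globally generated.
\end{theor}

\subsection{A large linear system of bounded weight.}

\begin{lemma}\label{lsections}
Let $W$ be a smooth projective $n$-fold, $L$ a big base point free divisor, and $A$ a big divisor. Then $h^0(K_W+A+nL)\geqslant\vol(A)/(n!\,n^n)$.
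\end{lemma}

\begin{proof}
The left side does not change when $A$ and $L$ are pulled back to a smooth blow-up. By Fujita approximation \cite[11.4.4]{La}, it suffices to prove the following: if $P$ is a nef and big $\Q$-divisor and $A-nP$ is $\Q$-effective, then $h^0(K_W+A+nL)\geqslant P^n/n!$.

For $n=1$ this follows from Riemann--Roch. For $n\geqslant2$, let $\mu\geqslant0$ be the largest integer smaller than $P^n/(nP^{n-1}\cdot L)$. By Siu's inequality \cite[2.2.15]{La}, $P-\mu L$ is big. So $A\sim_\Q(n-1)P+\mu L+D$ with $D\geqslant0$. After blowing up, we can assume that $D$ has simple normal crossings. Put
$$A'=A-\mu L-\lfloor D\rfloor\sim_\Q(n-1)P+\{D\}.$$
By Kawamata--Viehweg vanishing, $H^1(K_W+A'+jL)=0$ for $j\geqslant0$. So for a general $W_1\in|L|$ and $j\geqslant n-1$, induction on $n$ gives
$$h^0(K_W+A'+(j+1)L)-h^0(K_W+A'+jL)=h^0(W_1,K_{W_1}+A'+jL)\geqslant\frac{P^{n-1}\cdot L}{(n-1)!}.$$
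Summing over $j=n-1,\ldots,n-1+\mu$, we get
$$h^0(K_W+A+nL-\lfloor D\rfloor)\geqslant(\mu+1)\frac{P^{n-1}\cdot L}{(n-1)!}\geqslant\frac{P^n}{n!}.\qedhere$$
\end{proof}

From now on we put
$$r=2+(n+1)r_0,\qquad M_0=M_{R_r},\qquad a(E)=a_E(R_r),\qquad \hat a(E)=\hat a_{R_r}(E).$$

\begin{sledst}\label{corlarge}
The space $R_r$ is birational, and $M_0^n\geqslant c_1v$.
\end{sledst}

\begin{proof}
Apply Lemma \ref{lsections} to $L=M_{R_{r_0}}$ and $A=K_W+\Sigma_W$, noting that $\vol(A)\geqslant v$. Since $2K_W+\Sigma_W\leqslant2(K_W+\Delta_W)$, we get $\dim R_{2+nr_0}\geqslant v/(n!\,n^n)>0$. The space $R_r$ contains $R_{2+nr_0}R_{r_0}$. So it is birational and satisfies the same lower bound. Finally, the degree $M_0^n$ of its image is at least $\dim R_r-n\geqslant\dim R_r/(n+1)$.
\end{proof}

\subsection{Extracting deficient divisors.}
Note that $a(E)$ is a positive integer, and $a(E)\geqslant r/e(E)$.

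\begin{defin}
A divisor $E$ over $Z$ is \emph{deficient} if $a(E)<r$.
\end{defin}

Every deficient divisor has $e(E)>1$. There are finitely many of them. Indeed, take a model $W$ mapping to $Z_{R_r}$ on which $\Theta=\sum_{D\subset W}(1-a(D)/r)D$ has simple normal crossings. Then $r(K_W+\Theta)\sim M_0$, and $a(E)/r$ is the log discrepancy of $E$ with respect to $(W,\Theta)$. The coefficients of $\Theta$ are smaller than $1$, so \cite[2.36]{KM} applies.

\begin{lemma}\label{lstep}
Let $U\subset R_k$ be birational. There is a non-zero $U''\subset R_{k''}$, with $k''$ bounded in terms of $n$ and $k$, such that $U'=UU''$ satisfies
$$\hat a_{U'}(E)\leqslant\hat a_U(E)-1$$
for every deficient $E$ whose center on $Z_U$ has dimension at most $n-2$.
\end{lemma}

\begin{proof}
{\it I: constructing the linear system.} Choose a model $W$ with a morphism $f:W\to Z_U$, on which all deficient divisors appear and have simple normal crossings. For $0\leqslant j\leqslant n-2$, let $T_j$ be the set of deficient divisors whose center on $Z_U$ has dimension $j$. For a prime divisor $D\subset W$, put
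$$b_j(D)=\begin{cases}a(D)+1&\text{if }D\in T_j,\\ \min(a(D),r)&\text{otherwise.}\end{cases}$$
Then $r/e(D)\leqslant b_j(D)\leqslant r$. The divisor $B_j=\sum_D(1-b_j(D)/r)D$ has simple normal crossings, and its coefficients lie in $[0,1)$. Put $l=r(n+1)$. By Theorem \ref{thps}, the sheaf
$$\mathcal F_j=f_*\O_W(r(K_W+B_j))\otimes\O(l)$$
is globally generated. Its stalk at a point $\xi\in Z_U$ consists of the forms $\sigma$ of weight $r+kl$ such that
\begin{equation}\label{eqstalk}
a_D(\sigma)\geqslant b_j(D)+l\,a_D(U)\quad\text{for all $D\subset W$ with }\xi\in f(D).
\end{equation}
Hence its space of global sections $U_j$ is contained in $R_{r+kl}$. Define
$$U''=\prod_{j=0}^{n-2}U_j\cdot(U_j+R_rU^l).$$

{\it II: dividing the maximal ideal.} Fix $E\in T_j$. Let $\xi$ be its center on $Z_U$, let $\mathfrak m$ be the maximal ideal of $\O_{U,E}$, and put $\O'=\O_{U',E}\supset\O_{U,E}$. Choose $\omega\in R_r$, $u\in U$ and $\sigma_0\in U_j$, each of minimal log order along $E$ in its space. Consider the function
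$$\varphi=\sigma_0/(\omega u^l).$$
By \eqref{eqstalk}, we have $\ord_E\varphi\geqslant1$. The form $\omega u^l$ has minimal log order along $E$ in $U_j+R_rU^l$, so $\varphi\in\O'$. Similarly, $\sigma/\sigma_0\in\O'$ for all $\sigma\in U_j$.

Let $g\in\mathfrak m$. Then $g\omega u^l$ satisfies \eqref{eqstalk}. Indeed, $\ord_Dg\geqslant0$ for every $D$ with $\xi\in f(D)$. If moreover $D\in T_j$, then the center of $D$ is $\xi$ for dimension reasons, so $\ord_Dg\geqslant1$. By global generation, $g\omega u^l$ is an $\O_{U,E}$-linear combination of elements of $U_j$. Dividing by $\sigma_0$, we obtain
\begin{equation}\label{eqdiv}
\mathfrak m\subset\varphi\,\O'.
\end{equation}

{\it III: comparing differentials.} Lift a transcendence basis of the residue field of $\xi$ to $z_1,\ldots,z_j\in\O_{U,E}$. By Nakayama's lemma, the module of differentials of $\O_{U,E}$ is generated by the $dz_i$ and the $dg$ with $g\in\mathfrak m$. So $\hat a_U(E)$ is attained at a wedge product of such generators. This product has at least $n-j\geqslant2$ factors of the second kind.

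By \eqref{eqdiv}, each of those factors has the form $\varphi\,dh+h\,d\varphi$ with $h\in\O'$. Since $d\varphi\wedge d\varphi=0$, the product equals $\varphi$ times an $\O'$-linear combination of forms $df_1\wedge\ldots\wedge df_n$ with $f_i\in\O'$. Therefore $\hat a_U(E)\geqslant1+\hat a_{U'}(E)$.
\end{proof}

Put $\lambda=(n+2)r+1$.

\begin{utver}\label{propextract}
There is a subspace $U=R_rU''\subset R_k$ with bounded $k$, such that every deficient divisor $E$ with $\hat a(E)<\lambda$ has a center of dimension $n-1$ on $Z_U$.
\end{utver}

\begin{proof}
Starting from $R_r$, apply Lemma \ref{lstep} $\lambda$ times. The dimension of the center of $E$ never decreases. If it remained smaller than $n-1$, we would get $\hat a_U(E)\leqslant\hat a(E)-\lambda<0$, which is impossible.
\end{proof}

\subsection{The cost of vanishing along a divisor.}\label{sscost}
Fix $U$ and $k$ as in Proposition \ref{propextract}, and put $M=M_U$. Both $M_0$ and $M-M_0$ are pullbacks of base point free divisors on $Z_U$.

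Choose a model $W$ mapping to $Z_U$ such that $\Sigma_W$ has simple normal crossings. By \cite{BCHM}, the klt pair $(W,\frac56\Sigma_W)$ has a $\Q$-factorial minimal model $(W',\frac56\Sigma')$ over $Z_U$. Here $\Sigma'$ is the image of $\Sigma_W$, so it is the branch divisor on $W'$. Divisors that are not exceptional over $Z_U$ survive on $W'$. Put
$$Q=K_{W'}+\tfrac56\Sigma'+(2n+1)M.$$

\begin{lemma}\label{lQ}
The divisor $Q-M$ is nef, and $Q^{n-1}\cdot\Sigma'\leqslant c_2v$.
\end{lemma}

\begin{proof}
By the cone theorem \cite[3.7]{KM}, every $(K_{W'}+\frac56\Sigma')$-negative extremal ray is spanned by a curve of degree at least $-2n$. Such a curve is not contracted over $Z_U$, so its $M$-degree is at least $1$. This proves that $Q-M$ is nef.

Since $K_W+(n+1)M$ has a section, we have
$$Q^n=\vol\big(K_W+\tfrac56\Sigma_W+(2n+1)M\big)\leqslant\vol\big(2K_W+\Sigma_W+(3n+2)M\big)\leqslant(2+(3n+2)k)^nv.$$
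For the same reason $Q-\frac56\Sigma'$ is $\Q$-effective, so $Q^{n-1}\cdot\Sigma'\leqslant\frac65Q^n$.
\end{proof}

Let $\pi:X'\to W'$ be the normalization of $W'$ in $\C(X)$. Put $V_m=H^0(X',m\pi^*M_0)$. By Corollary \ref{corlarge},
\begin{equation}\label{eqVm}
\dim V_m\geqslant c_1\,d\,v\,m^n/n!+o(m^n).
\end{equation}

\begin{lemma}\label{lcost}
Let $E$ be a component of $\Sigma'$ that is not exceptional over $Z_U$, and let $F$ be a component of $\pi^{-1}(E)$. The sections vanishing along $F$ to order at least $\lambda m$ form a subspace of $V_m$ of codimension at most
$$c_3\deg(F/E)\,(Q^{n-1}\cdot E)\,m^n+o(m^n).$$
\end{lemma}

\begin{proof}
This is clear for $n=1$, so let $n\geqslant2$. Let $\rho$ be the ramification index of $F$, and $F^\nu$ its normalization. We bound the poles of the leading coefficient of a section along $F$.

{\it I: describing the conormal line of $E$.} Since $E$ is not exceptional over $Z_U$, there are $u_0,\ldots,u_{n-1}\in U$ such that the functions $u_i/u_0$, $i\geqslant1$, are algebraically independent on $E$. Then
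$$\eta=u_0^n\,d(u_1/u_0)\wedge\ldots\wedge d(u_{n-1}/u_0)$$
is a regular $(n-1)$-form with values in $\O(nM)$, and its restriction to $E$ is non-zero. Consider the $\Q$-Cartier divisor
$$A=6K_{W'}+5\Sigma'+6nM=6\big(Q-(n+1)M\big).$$
For a uniformizer $y$ along $E$, the expression $\theta(y)=(\eta\wedge dy)^6/y^5$ is a rational section of $\O(A)$ that generates it at the generic point of $E$. If $y$ is multiplied by a unit, then $\theta(y)|_E$ is multiplied by the restriction of that unit.

Fix a uniformizer $\tau$ along $F$. Then
$$\vartheta=\big(\tau^\rho\,\theta(y)/y\big)\big|_F$$
is a non-zero rational section of the pullback of $A$ to $F^\nu$, independent of $y$. Put $D_F=\frac1\rho\dv\vartheta$. This is a $\Q$-divisor on $F^\nu$ with $D_F\sim_\Q\frac1\rho\pi^*A$.

{\it II: the poles of the leading coefficient.} Let $s\in V_m$ vanish along $F$ to order exactly $j$, and put $s_j=(s/\tau^j)|_F$. We claim that
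\begin{equation}\label{eqlead}
\dv s_j+jD_F\geqslant0.
\end{equation}
Equivalently, the section
$$s_j^\rho\,\vartheta^j=\big((s^\rho/y^j)\cdot\theta(y)^j\big)\big|_F$$
has no poles on $F^\nu$. We check this near a general point of a prime divisor of $F^\nu$. Its image is a general point of a subvariety of codimension $2$ in $W'$.

A klt variety has quotient singularities in codimension $2$ \cite[Proposition 9.3]{GKKP}. So near this point $W'$ is the quotient of a ball $\mathbb B\subset\C^n$ by a finite group acting freely in codimension $1$. The preimage $\widetilde\Sigma\subset\mathbb B$ of $\Sigma'$ is reduced, and $(\mathbb B,\frac56\widetilde\Sigma)$ is klt. A reduced plane curve germ with log canonical threshold greater than $5/6$ is smooth or a node. As our point is general, there are coordinates $(x,y,z_3,\ldots,z_n)$ on $\mathbb B$ in which $\widetilde\Sigma=\{x^\delta y=0\}$ with $\delta\in\{0,1\}$.

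The map $\pi$ is unramified in codimension $1$ outside $\Sigma'$. By purity and Abhyankar's lemma, the germ of $X'$ is therefore dominated by a Kummer cover $\widetilde{\mathbb B}$ of $\mathbb B$ with coordinates $(x^{1/e},y^{1/e},z_3,\ldots,z_n)$. After interchanging $x$ and $y$ if necessary, the divisor $\{y^{1/e}=0\}$ maps onto the given branch of $F$.

By step I, we may compute $s_j^\rho\vartheta^j$ using this coordinate $y$. The section $s^\rho/y^j$ is holomorphic on $\widetilde{\mathbb B}$, because $s^\rho$ and $y^j$ have the same order along $\{y^{1/e}=0\}$. After trivializing $M$, the pullback of $\O(A)$ to $\mathbb B$ is generated by
$$(dx\wedge dy\wedge dz_3\wedge\ldots\wedge dz_n)^6/(x^\delta y)^5.$$
Since $\eta$ is holomorphic, $\theta(y)$ is a holomorphic multiple of this generator. So $s_j^\rho\vartheta^j$ becomes holomorphic on a finite cover of the germ of $F^\nu$. This proves \eqref{eqlead}.

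{\it III: counting.} Filter $V_m$ by the order of vanishing along $F$. By \eqref{eqlead}, the $j$-th graded piece embeds into $H^0(F^\nu,\lfloor m\pi^*M_0+jD_F\rfloor)$.

The pullback $P$ of $Q$ to $F^\nu$ is nef and big, by Lemma \ref{lQ}. Both $P$ and $6P-D_F$ are $\Q$-effective. Choose a positive integer $i$ such that $iP$ and $i(6P-D_F)$ are Cartier and have sections. Dividing $j$ by $i$ with remainder, we see that for all $j<\lambda m$ the graded piece has dimension at most
$$h^0\big(F^\nu,\;m\pi^*M_0+6i\lceil\lambda m/i\rceil P+D_0\big),$$
where $D_0$ is a fixed divisor. The divisors $\pi^*M_0$ and $P-\pi^*M_0$ are nef. By asymptotic Riemann--Roch, this dimension is at most
$$(6\lambda+1)^{n-1}P^{n-1}\,m^{n-1}/(n-1)!+o(m^{n-1}).$$
It remains to sum over $j<\lambda m$ and to note that $P^{n-1}=\deg(F/E)\,Q^{n-1}\cdot E$.
\end{proof}

\subsection{Proof of Theorem \ref{thfpr}.}
We regard $s\in V_m$ as a form of weight $rm$ on $X$. Let $F$ be any divisor over $X$, lying above a divisor $E$ over $Z$ with ramification index $\rho$. Then
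$$a_F(s)=\rho\,m\,a(E)+\ord_F(s),$$
where $\ord_F(s)\geqslant0$ is the order of $s$ as a section of $m\pi^*M_0$. Put $J=J_{R_r}$. The form $sJ^m$ has weight $\lambda m$, and \eqref{eqjac} gives
\begin{equation}\label{eqfinal}
a_F(sJ^m)\geqslant m\rho\big((n+2)\,a(E)+\hat a(E)\big)+\ord_F(s).
\end{equation}
The right side is at least $\lambda m$ if $\rho\,a(E)\geqslant r$, and also if $\hat a(E)\geqslant\lambda$. Call $F$ \emph{bad} if neither of these inequalities holds. By \eqref{eqfinal}, the form $sJ^m$ is regular on a smooth projective model of $X$ as soon as $\ord_F(s)\geqslant\lambda m$ for all bad $F$.

If $F$ is bad, then $E$ is deficient and $\hat a(E)<\lambda$. By Proposition \ref{propextract}, $E$ is a component of $\Sigma'$ that is not exceptional over $Z_U$. So Lemma \ref{lcost} applies to $F$. Moreover,
$$\rho<r/a(E)\leqslant\min(r,e(E)).$$

Let $g\in G$ generate an inertia group of $E$; its order is $e(E)$. The divisors $F$ above $E$ correspond to the orbits of the decomposition group on $G/H$. The orbit of $F$ consists of $\deg(F/E)$ cycles of $g$, each of length $\rho$. If $F$ is bad, these cycles are fixed pointwise by $g^\rho$, where $g^\rho\neq1$ and $\rho<r$. By the assumption on fixed points,
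$$\sum_{F\text{ bad, above }E}\deg(F/E)\leqslant r\,\varepsilon\,d.$$

By Lemmas \ref{lQ} and \ref{lcost}, all the bad divisors together impose at most
$$c_2c_3\,r\,\varepsilon\,d\,v\,m^n+o(m^n)$$
linear conditions on $V_m$. Choose $\varepsilon=c_1/(2\,n!\,c_2c_3r)$. Then \eqref{eqVm} shows that a smooth projective model of $X$ has at least $c_1dv\,m^n/(2\,n!)+o(m^n)$ linearly independent regular forms of weight $\lambda m$. Therefore
$$\vol(X)\geqslant\frac{c_1}{2\lambda^n}\,d\,v=\frac{c_1}{2\lambda^n}\cdot\frac{\vol(Y)}{|H|}.\eqno\square$$

\section{Primitive Galois groups and the proof of Theorem \ref{thmain}}\label{secgroups}

\subsection{Preliminaries from group theory.}
For a finite simple group $S$, let $m(S)$ be the smallest index of a proper subgroup. Then $|S|\leqslant m(S)!$. We use the classification of finite simple groups and two estimates for a primitive almost simple group $L$ whose socle $S$ is of Lie type over $\F_q$.

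-- By \cite[Theorem 1]{LSa}, $\fpr(g)\leqslant4/(3q)$ for all $g\neq1$, unless $S$ belongs to a finite list or $S=PSL_2(q)$. In the latter case $\fpr(g)=O(q^{-1/2})$.

-- By \cite{LSh}, there is an absolute constant $\delta>0$ with the following property. If $S$ is classical and the action is not a subspace action, then $\fpr(g)<|g^L|^{-\delta}$ for all $g$ of prime order.

The next lemma is a routine consequence of these results; compare \cite[Section 2]{BG}.

\begin{lemma}\label{lgroups}
For every $\varepsilon>0$ there is $C$ with the following property. If a primitive group $G$ with socle $S^t$ has an element $g\neq1$ with $\fpr(g)>\varepsilon$, then one of the cases 1)--3) of Theorem \ref{thmain} holds.
\end{lemma}

\begin{proof}
We may assume that $m(S)$ is large in terms of $\varepsilon$, and that $g$ has prime order. By the O'Nan--Scott theorem \cite{LPS}, there are two possibilities. Either $G$ has a regular normal subgroup $A$ that is a power of $S$. Or $G\subset L\wr\sym_k$ in product action on a set $\Gamma^k$, $k\geqslant1$, where $L$ is primitive on $\Gamma$, is almost simple or of simple diagonal type, and has a power of $S$ as its socle.

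In the first case, $\fpr(g)=1/[A:C_A(g)]\leqslant1/m(S)$, which is impossible. In the second case, an element that permutes the coordinates non-trivially has $\fpr\leqslant1/|\Gamma|\leqslant1/m(S)$. So some non-trivial element $h\in L$ of prime order has $\fpr(h)>\varepsilon$ on $\Gamma$.

Suppose that $L$ is of diagonal type. Then $\Gamma$ is the quotient of $S^j$, $j\geqslant2$, by the right action of the diagonal. We may assume that $h$ acts by $(s_i)\mapsto(\alpha(s_{\sigma(i)}))$, with $\alpha\in\operatorname{Aut}S$ and $\sigma\in\sym_j$. A fixed point satisfies
$$\alpha\big(s_{\sigma(i)}s_{\sigma(l)}^{-1}\big)=s_is_l^{-1}\quad\text{for all }i,l.$$

-- If $\sigma=1$, then $\alpha\neq1$ and $\fpr(h)\leqslant1/m(S)$.

-- If $\sigma\neq1$ and $j\geqslant3$, choose $i\neq\sigma(i)$ and $l\notin\{i,\sigma(i)\}$. The equation determines $s_{\sigma(i)}$ from the other entries, so $\fpr(h)\leqslant1/|S|$.

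-- If $\sigma\neq1$ and $j=2$, we count the elements $s\in S$ with $\alpha(s)=s^{-1}$. For $\alpha^2\neq1$, they lie in the proper subgroup fixed by $\alpha^2$. For $\alpha^2=1$, they give involutions of $S\rtimes\Z/2\Z$. This group has at most $4|S|/m(S)$ conjugacy classes. The number of its involutions is at most the sum of its character degrees, hence at most $|S|\sqrt{8/m(S)}$.

In each case $\fpr(h)\leqslant\varepsilon$, a contradiction. So $L$ is almost simple and $k=t$. If $S$ is not alternating, it is of Lie type, and the first estimate bounds $q$. As $|S|$ is large, $S$ is then classical. Since $|h^L|\geqslant m(S)$, the second estimate shows that $\Gamma$ is a subspace action.
\end{proof}

\subsection{Simple groups acting on varieties not of general type.}
We recall \cite[Theorem 1.6]{BGT}. Let $A$ be a finite symmetric subset of a group, containing $1$, such that $A^2$ is covered by $K$ left translates of $A$. Then there are a subgroup $G_0$ and a normal subgroup $N_0$ of $G_0$ such that $G_0/N_0$ is nilpotent, $N_0\subset A^4$, and $A$ is covered by $\ell$ left cosets of $G_0$. The integer $\ell$ depends only on $K$.

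The next lemma is a variant of the generalized Margulis lemma of the same paper.

\begin{lemma}\label{ldoubling}
Consider a metric space in which, for every $\rho>0$, a closed ball of radius $2\rho$ contains at most $K$ points at pairwise distances greater than $\rho$. If a non-abelian finite simple group $S$ acts on it faithfully by isometries, then $|S|$ is bounded in terms of $K$.
\end{lemma}

\begin{proof}
Choose a point $y$ not fixed by $S$, and let $S_\rho$ be the set of elements that move $y$ by at most $\rho$. This set is symmetric, and $S_\rho S_{\rho'}\subset S_{\rho+\rho'}$. By the assumption, $S_{2\rho}$ is covered by $K$ left translates of $S_\rho$.

Let $\rho>0$ be the smallest number such that $S_\rho$ generates $S$. Apply the quoted theorem to $A=S_{\ell\rho}$. The number of left cosets of $G_0$ that meet $S_\rho^j$ grows strictly with $j$ until all cosets are reached. Since $S_\rho^\ell\subset A$, the index of $G_0$ is at most $\ell$.

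If $|S|>\ell!$, simplicity gives $G_0=S$ and then $N_0=S$. Hence $S=S_{4\ell\rho}$, and $S$ is covered by a number of translates of $S_{\rho/2}$ that is bounded in terms of $K$. So the proper subgroup generated by $S_{\rho/2}$ has bounded index, and $|S|$ is bounded.
\end{proof}

\begin{utver}\label{propsimple}
Let $F$ be a smooth projective variety of dimension at most $n$ that is rationally connected or has Kodaira dimension $0$. Then the non-abelian finite simple groups $S$ of birational automorphisms of $F$ have order bounded in terms of $n$.
\end{utver}

\begin{proof}
Let $F$ be rationally connected. By \cite{PrS} and \cite{Bi}, every finite group of birational automorphisms of $F$ has a normal abelian subgroup of bounded index. This bounds $|S|$.

Let $F$ have Kodaira dimension $0$. Here we use the facts (A) and (B) of Remark \ref{remdep}. By (A), $F$ has a $\Q$-factorial terminal model $F_0$ with $K_{F_0}\sim_\Q0$. The group $S$ acts on $F_0$ by maps that are isomorphisms in codimension $1$ \cite[3.52]{KM}. Let $D$ be the sum of the $S$-translates of an effective ample divisor.

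The pair $(F_0,\delta D)$ is klt for small $\delta>0$. So by \cite{BCHM} the section ring of $D$ is finitely generated. Its $\operatorname{Proj}$ is a birational model $F_1$ with canonical singularities and $K_{F_1}\sim_\Q0$. The group $S$ acts on $F_1$ regularly and preserves an ample class.

The singular Ricci-flat metric in this class is unique \cite{EGZ}, so $S$ acts by isometries on the completion of the smooth locus. By (B), this space satisfies the Bishop--Gromov inequality. Hence it satisfies the assumption of Lemma \ref{ldoubling}, with $K$ depending only on $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thmain}.}
Let $\varepsilon$ be the smallest of the constants of Theorem \ref{thfpr} in dimensions $1,\ldots,n$. By Lemma \ref{lgroups}, we may assume that $\fpr(g)\leqslant\varepsilon$ for all $g\neq1$. The variety $Y/H$ is rationally connected, so it is not of general type. By Theorem \ref{thfpr}, neither is $Y$. If $S$ is cyclic, we are in case 4). It remains to bound $|S|$ when $S$ is non-abelian.

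Consider the smooth projective varieties $Y'$ with a faithful action of $G$ and an equivariant dominant rational map $Y\dashrightarrow Y'$. Choose one of the smallest dimension. The quotient $Y'/H$ is dominated by $Y/H$, so it is rationally connected. By Theorem \ref{thfpr}, $Y'$ is not of general type.

If $Y'$ is uniruled, let $Y'\dashrightarrow B$ be its maximal rationally connected fibration. Otherwise $Y'$ has non-negative Kodaira dimension by (A), and we let $Y'\dashrightarrow B$ be its Iitaka fibration. In both cases the fibration is $G$-equivariant and $\dim B<\dim Y'$. By the choice of $Y'$, the action of $G$ on $B$ is not faithful.

The kernel of this action contains a minimal normal subgroup of $G$, and hence a copy of $S$. This copy acts faithfully on a very general fiber, which is rationally connected or has Kodaira dimension $0$. Proposition \ref{propsimple} bounds $|S|$, so we are in case 1). \hfill$\square$

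\medskip
{\it Proof of Corollary \ref{cor}.} 1) Let $G$ be simple. Replacing $H$ with a maximal subgroup that contains it, we get a primitive problem with the same Galois group and a rationally connected solution space. Theorem \ref{thmain} leaves finitely many groups of Lie type of each rank.

2) A $3$-transitive group of degree $d>24$ that does not contain the alternating group is either affine with $d$ a power of $2$, or has socle $PSL_2(d-1)$, see \cite{Ca}. Theorem \ref{thmain} excludes the latter for large $d$. \hfill$\square$

\end{document}
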